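\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,booktabs,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}
\theoremstyle{definition}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}
\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\err}{err}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Sat}{Sat}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\fold}{fold}
\DeclareMathOperator{\Inv}{Inv}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sss}{\mathsf{s}}
\newcommand{\ttt}{\mathsf{t}}
\newcommand{\reco}{\leftrightsquigarrow}
\newcommand{\cP}{\textup{\textbf{P}}}
\newcommand{\NP}{\textup{\textbf{NP}}}
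\newcommand{\PSPACE}{\textup{\textbf{PSPACE}}}
\newcommand{\Gap}[1]{\textup{\textsf{Gap}$_{#1}$ \textsf{CSP}$(\Gamma)$ \textsf{Reconfiguration}}}

\title{A Dichotomy Theorem for Approximate Reconfiguration}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In a reconfiguration problem for constraint satisfaction, one assignment must be turned into another by changing one variable at a time. Ohsaka's Reconfiguration Inapproximability Hypothesis, now a theorem, says that for some types of constraints this task remains \PSPACE-hard when a small fraction of the constraints may be violated along the way. We determine exactly which types of constraints behave in this way under almost perfect completeness.

Let $\Gamma$ be any finite set of relations on any finite domain. Delete dominated values for as long as possible, and then add all constants. If the resulting language has \emph{bounded width}, then every transformation that violates a vanishing fraction of the constraints can be replaced by one of \emph{linear length} that also does, so the gap problem is in \NP. Otherwise there is $\delta>0$ such that, for every $\eps>0$, it is \PSPACE-complete to distinguish value at least $1-\eps$ from value below $1-\delta$, and transformations of \emph{exponential length} can be necessary. This is a reconfiguration counterpart of Barto and Kozik's characterization of robust satisfiability.

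The first case is proved by a shortening procedure built on pointed operations. The core of the second case is a \PSPACE-hardness theorem for linear equations, whose exact reconfiguration problem is trivial.
\end{abstract}

\section{Introduction}

\emph{Combinatorial reconfiguration} asks whether one solution of a search problem can be turned into another by small steps \cite{IDH11}. For a constraint satisfaction problem (CSP), a step changes the value of one variable. Already for 3-SAT this question is \PSPACE-complete, and exponentially many steps can be necessary \cite{GKMP09}. One may hope that both difficulties disappear if the intermediate assignments are allowed to violate a small fraction of the constraints.

Ohsaka \cite{Ohs23} formulated the \emph{Reconfiguration Inapproximability Hypothesis} (RIH), which denies this hope, and derived from it the \PSPACE-hardness of approximating many reconfiguration problems. RIH was proved by Hirahara and Ohsaka \cite{HO24} and by Guruswami, Karthik C.~S., Manurangsi, Ren, and Wu \cite{GKMRW}. Later work has sharpened the factors for individual problems.

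These results do not tell us which constraints cause the hardness. For example, the reductions of \cite{Ohs23} have perfect completeness for 3-SAT but completeness $\frac{7}{10}$ for 2-SAT. Linear equations admit no hardness with perfect completeness unless $\cP=\PSPACE$, because their exact reconfiguration problem is trivial. We study the following question for all types of constraints at once:
\begin{quote}
\emph{If some transformation keeps almost all constraints satisfied, must there be a short one that does so? If not, is the problem \PSPACE-hard?}
\end{quote}

\subsection{Our Criterion}

A \emph{constraint language} $\Gamma$ is a finite family of nonempty relations on a finite set $A$. A value $a$ is \emph{dominated} by $b\ne a$ if replacing any single occurrence of $a$ by $b$, in any tuple of any relation of $\Gamma$, gives a tuple of the same relation. To \emph{fold} $a$ is to delete it from $A$ and restrict all relations to the remaining values. Fold repeatedly, in any order, until no value is dominated. Call the result $\Gamma^\circ$, and let
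\[
\Gamma^*\triangleq\Gamma^\circ\text{ together with the unary relation $\{a\}$ for every remaining value $a$}.
\]
Our criterion is whether $\Gamma^*$ has \emph{bounded width}, that is, whether satisfiability of its instances is decided by local consistency checking \cite{FV98}. This property is decidable \cite{BK14}. For instance, 2-SAT and Horn-SAT have bounded width, while linear equations and 3-colouring do not.

\subsection{Our Results}

The \emph{value} of a reconfiguration sequence is the least fraction of constraints satisfied by any of its assignments. \Gap{c,s} asks whether the best value is at least $c$ or less than $s$. Formal definitions appear in Section~\ref{sec:pre}.

\begin{theorem}[Main]\label{thm:main}
Let $\Gamma$ be any constraint language.
\begin{enumerate}
\item Suppose that $\Gamma^*$ has bounded width. For every $\delta>0$ there are $\eps>0$ and $N$ with the following property. In any instance with $n$ variables, two assignments joined by a sequence of value at least $1-\eps$ are joined by a sequence of value at least $1-\delta$ and length at most $Nn$. In particular, \Gap{1-\eps,1-\delta} is in \NP.
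\item Otherwise, there is $\delta>0$ such that \Gap{1-\eps,1-\delta} is \PSPACE-complete for every $\eps\in(0,\delta)$, even when both given assignments satisfy all constraints. Moreover, for infinitely many $n$ there are \textsc{yes} instances with $n$ variables in which every sequence of value at least $1-\delta$ has length $2^{n^{\Omega(1)}}$.
\end{enumerate}
\end{theorem}

The statements about length are unconditional. They show that the two cases exclude each other, so the criterion does not depend on the order of folding. Table~\ref{tab:examples} shows that the dividing line differs from that of exact reconfiguration. The theorem also explains the role of 2-SAT in \cite{Ohs23}: unless $\NP=\PSPACE$, no reduction can bring its completeness arbitrarily close to $1$ while keeping a fixed gap.

\begin{table}[ht]
\centering
\begin{tabular}{lll}
\toprule
Constraints & Exact problem \cite{GKMP09,BC09,CHJ11} & Theorem~\ref{thm:main}\\
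\midrule
2-SAT, Horn-SAT & in \cP & in \NP\\
3-XOR, 1-in-3-SAT, 3-colouring & in \cP & \PSPACE-complete\\
3-SAT, 4-colouring & \PSPACE-complete & \PSPACE-complete\\
\bottomrule
\end{tabular}
\caption{Exact reconfiguration and gap reconfiguration with almost perfect completeness.}
\label{tab:examples}
\end{table}

\paragraph{Shortening a sequence.}
A polymorphism combines $m$ assignments into a new one, but it may multiply the number of violated constraints by $m$. The given sequence can be exponentially long, so we cannot afford to shorten it a little at a time. Instead, we keep a list of possible values for each variable and cut the sequence into segments. Each segment stops as soon as it generates the entire list on a noticeable set of variables.
\begin{itemize}
\item Before it stops, a segment essentially uses smaller lists, so induction shortens it.
\item Among boundedly many segments, two have noticeably overlapping sets of variables. A \emph{pointed operation} \cite{BK14,BKS15} gives a detour between them that is essentially constant on the overlap. The detour again uses smaller lists.
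\end{itemize}
The recursion has bounded depth and bounded branching, whatever the original length.

\paragraph{Hardness.}
Languages that can simulate 3-SAT can be handled by RIH and gadgets. The essential case is that of linear equations over a finite abelian group. We use long codes with noise, as H{\aa}stad does \cite{Has01}. The new difficulty is that a dishonest sequence can hold a \emph{linear combination} of encoded solutions, whose terms may appear and cancel over time. There is no single solution for the soundness proof to follow. We prove a conservation law instead: the sum of the coefficients of the solutions reachable from the start never changes.

\subsection{Additional Related Work}

The closest static result is the theorem of Barto and Kozik \cite{BK16}, conjectured by Guruswami and Zhou \cite{GZ12}. Assuming $\cP\ne\NP$, it says that almost satisfying assignments of almost satisfiable instances can be found efficiently exactly for languages of bounded width. Its algorithm rounds a semidefinite program and produces one assignment; we do not use it. Its hardness part passes through linear equations \cite{Has01,DK13}, and we follow that plan.

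For exact reconfiguration, Gopalan, Kolaitis, Maneva, and Papadimitriou \cite{GKMP09} proved a Boolean dichotomy for both complexity and diameter, later corrected by Schwerdtfeger \cite{Sch14}. See \cite{BC09,CHJ11,Wro20} for particular languages on larger domains. The relation between folding and frozen configurations goes back to Brightwell and Winkler \cite{BW00}; see \cite{BBDL21} for relational structures.

For approximate reconfiguration, Hirahara and Ohsaka found the asymptotically optimal factors for $k$-Cut and E$k$-SAT \cite{HO25a,HO25b}. For unrestricted $q$-ary constraints over large alphabets and perfect completeness, they showed that soundness $2^{1-q}$ separates membership in \NP{} from \PSPACE-hardness \cite{HO26}. Their hardness proof uses direct product tests \cite{DG08,IKW12}. Our decoding borrows from those tests the idea of fixing a small tuple and extending it by plurality vote. Agreement tests for lists were studied in \cite{GK23}; our lists carry coefficients and may cancel under restriction.

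\section{Preliminaries}\label{sec:pre}

\paragraph{Notations.}
Let $[n]\triangleq\{1,\dots,n\}$. We write $r$ for the largest arity in $\Gamma$.

\subsection{Constraint Satisfaction and Reconfiguration}

An instance of $\mathsf{CSP}(\Gamma)$ has a variable set $V$ and a nonempty multiset of constraints $R(v_1,\dots,v_p)$ with $R\in\Gamma$. Variables may repeat within a constraint. For $\sigma\colon V\to A$, let $\cost(\sigma)$ be the fraction of constraints that $\sigma$ violates.

In a \emph{reconfiguration sequence}, or simply a \emph{sequence}, consecutive assignments differ in at most one variable. Its \emph{length} is its number of steps, its \emph{cost} is the largest cost of its terms, and its value is one minus its cost. The best value of a sequence from $\sigma_\sss$ to $\sigma_\ttt$ is denoted by $\val(\sigma_\sss\reco\sigma_\ttt)$.

\begin{problem}
\Gap{c,s} asks, given an instance and two assignments, whether $\val(\sigma_\sss\reco\sigma_\ttt)\ge c$ or $\val(\sigma_\sss\reco\sigma_\ttt)<s$.
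\end{problem}

This promise problem is in \PSPACE{} by Savitch's theorem. Call two assignments \emph{$\eta$-close} if at most an $\eta$-fraction of the constraints contain a variable on which they differ. Changing these variables one by one proves the following.

\begin{observation}\label{obs:close}
If $\sigma$ and $\sigma'$ are $\eta$-close, then they are joined by a sequence of length at most $|V|$ and cost at most $\cost(\sigma)+\eta$.
\end{observation}

Let $A^\circ$ be the domain of $\Gamma^\circ$. We identify instances over $\Gamma$ with instances over $\Gamma^\circ$. An assignment with values in $A^\circ$ has the same cost in both.

\begin{lemma}\label{lem:fold}
There is a map $\fold\colon A\to A^\circ$, equal to the identity on $A^\circ$, such that every assignment $\sigma$ is joined to $\fold\circ\,\sigma$ by a sequence of length at most $|A||V|$ and cost at most $\cost(\sigma)$.
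\end{lemma}
\begin{proof}
Suppose that $b$ dominates $a$. Changing a variable from $a$ to $b$ preserves every satisfied constraint, as we see by replacing its occurrences one at a time. Do this for all variables of value $a$, and repeat for each fold.
\end{proof}

In particular, applying $\fold$ to all terms of a sequence does not increase its cost or its length.

\subsection{Polymorphisms and Bounded Width}

A \emph{polymorphism} of a language is an operation on its domain that, applied coordinatewise, preserves each relation. The polymorphisms of $\Gamma^*$ are the polymorphisms $t$ of $\Gamma^\circ$ that are \emph{idempotent}, meaning that $t(a,\dots,a)=a$. From now on, ``polymorphism'' always refers to $\Gamma^*$.

A \emph{subuniverse} is a subset of $A^\circ$ closed under all polymorphisms. Singletons and the empty set are subuniverses. We write $\langle\beta\rangle$ for the subuniverse generated by a set or a tuple $\beta$. If $\beta$ is a $d$-tuple, the elements of $\langle\beta\rangle$ are the values $g(\beta)$ of the $d$-ary polymorphisms $g$.

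\begin{theorem}[\cite{LZ07,Val09,BK14,BKS15}]\label{thm:algebra}
\leavevmode
\begin{enumerate}
\item[(a)] If $\Gamma^*$ has bounded width, then every nonempty subuniverse $B$ has a \emph{pointed operation}. That is, there are a polymorphism $t$ of some arity $m$, a tuple $\mathbf a\in B^m$, and $b\in B$ such that $t(\mathbf c)=b$ for every $\mathbf c\in B^m$ that differs from $\mathbf a$ in at most one position.
\item[(b)] Otherwise, there are a subuniverse $B$, a nontrivial finite abelian group $G$, and a surjection $\pi\colon B\to G$ such that every polymorphism preserves
\[
R_\pi\triangleq\{(a,b,c)\in B^3\mid \pi(a)+\pi(b)=\pi(c)\}.
\]
\end{enumerate}
\end{theorem}

In the terminology of these papers, $\Gamma^*$ has bounded width exactly when its polymorphism algebra generates a congruence meet-semidistributive variety \cite{LZ07,BK14}. Part (a) is the characterization of this property in \cite{BKS15}. When the property fails, some subalgebra has a nontrivial quotient that is a reduct of a module \cite{Val09}, which gives (b).

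\section{Short Sequences for Languages of Bounded Width}\label{sec:short}

In this section we prove the first part of Theorem~\ref{thm:main}. By Lemma~\ref{lem:fold}, we may assume that $\Gamma=\Gamma^\circ$, at the price of adding $2|A|$ to $N$. Fix a pointed operation for each nonempty subuniverse, and let $m$ bound their arities.

Given an instance with $n$ variables, let $\mu$ be the distribution of the variable at a random position of a random constraint. A set $W\subseteq V$ meets at most an $r\mu(W)$-fraction of the constraints. Two assignments are \emph{$(\delta,N)$-connected} if they are joined by a sequence of cost at most $\delta$ and length at most $Nn$.

A family of \emph{lists} $L=(L_v)_{v\in V}$ gives each variable a subuniverse, possibly empty. Define
\[
\err_L(\sigma)\triangleq\cost(\sigma)+\mu\{v\mid\sigma(v)\notin L_v\}.
\]
The \emph{$L$-error} of a sequence is the maximum of $\err_L$ over its terms. The first part of Theorem~\ref{thm:main} is the case $d=|A|$ and $L_v=A$ of the next lemma.

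\begin{lemma}\label{lem:lists}
For every $d\ge1$ and $\delta>0$, there are $\eps>0$ and $N$ such that the following holds for all instances. If all lists have size at most $d$, then the endpoints of any sequence of $L$-error at most $\eps$ are $(\delta,N)$-connected.
\end{lemma}

We apply polymorphisms to assignments variable by variable.

\begin{observation}\label{obs:poly}
Let $g$ be a polymorphism of arity $p$.
\begin{enumerate}
\item[(a)] $\cost(g(\sigma_1,\dots,\sigma_p))\le\sum_i\cost(\sigma_i)$.
\item[(b)] If each $\sigma_i$ is $(\delta,N)$-connected to $\sigma$, then $g(\sigma_1,\dots,\sigma_p)$ is $(p\delta,pN)$-connected to $\sigma$.
\end{enumerate}
\end{observation}
\begin{proof}
A constraint satisfied by all arguments is satisfied by the result, which proves (a). For (b), move the arguments to $\sigma$ one after another. Each step changes the result in at most one variable, and the final result is $g(\sigma,\dots,\sigma)=\sigma$.
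\end{proof}

We prove Lemma~\ref{lem:lists} by induction on $d$. For $d=1$, the endpoints differ on a set of measure at most $2\eps$. By Observation~\ref{obs:close}, we can take $\eps=\delta/(2r+1)$ and $N=1$.

For the rest of the section, fix $d\ge2$ and $\delta>0$. Let $\eta$ and $M$ be the constants that Lemma~\ref{lem:lists} provides for $d-1$ and $\delta/d$. We may assume that $\eta\le\delta/d$. Put
\[
K\triangleq\lceil 3d/\eta\rceil,\qquad \kappa\triangleq\frac{\eta}{3(K|A|)^d}.
\]
Consider lists of size at most $d$. A \emph{witness} in a sequence consists of a $d$-tuple $\rho=(\rho_1,\dots,\rho_d)$ of its terms and a \emph{pattern} $\beta\in A^d$ with $|\langle\beta\rangle|=d$, such that the set
\[
U(\rho,\beta)\triangleq\{v\mid L_v=\langle\beta\rangle\text{ and }(\rho_1(v),\dots,\rho_d(v))=\beta\}
\]
has measure at least $\kappa$. Section~\ref{subsec:nowitness} treats sequences without a witness, Section~\ref{subsec:detour} builds detours between witnesses, and Section~\ref{subsec:together} combines the two.

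\subsection{Sequences Without a Witness}\label{subsec:nowitness}

\begin{claim}\label{clm:nowitness}
If a sequence has $L$-error at most $\eta/3$ and contains no witness, then any two of its terms are $(\delta/d,M)$-connected.
\end{claim}
\begin{proof}
For a set $F$ of terms, let
\[
L^F_v\triangleq\bigl\langle\{\sigma(v)\mid\sigma\in F\}\cap L_v\bigr\rangle\subseteq L_v.
\]
Start with $F=\emptyset$. While some term $\sigma$ has $\mu\{v\mid\sigma(v)\in L_v\setminus L_v^F\}>\eta/3$, add it to $F$. Each addition raises $\sum_v\mu(v)|L_v^F|$ by more than $\eta/3$, and this sum is at most $d$. So the process stops with $|F|\le K$.

Let $Z\triangleq\{v\mid |L^F_v|=d\}$. For $v\in Z$, the list $L_v$ is generated by at most $d$ values that members of $F$ take at $v$. Hence $v\in U(\rho,\beta)$ for some $\rho\in F^d$ and some pattern $\beta$. None of these pairs is a witness, so $\mu(Z)\le K^d|A|^d\kappa=\eta/3$.

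Set $L'_v\triangleq L^F_v$ for $v\notin Z$ and $L'_v\triangleq\emptyset$ for $v\in Z$. These lists have size at most $d-1$, and every term $\sigma$ satisfies
\[
\err_{L'}(\sigma)\le\err_L(\sigma)+\eta/3+\mu(Z)\le\eta.
\]
Apply the induction hypothesis to the part of the sequence between the two terms.
\end{proof}

\subsection{Detours Between Witnesses}\label{subsec:detour}

For a pattern $\beta$, let $t$ be the pointed operation of $\langle\beta\rangle$, with its tuple $(a_1,\dots,a_p)$ and its value $b$; here $p\le m$. Fix $d$-ary polymorphisms $g_1,\dots,g_p$ with $g_i(\beta)=a_i$. The \emph{anchor} of a witness $(\rho,\beta)$ is the assignment
\[
t\bigl(g_1(\rho),\dots,g_p(\rho)\bigr).
\]
Note that the anchor is obtained by applying one $d$-ary polymorphism to $\rho$.

\begin{claim}\label{clm:detour}
Let $(\rho,\beta)$ and $(\rho',\beta)$ be witnesses in a sequence of $L$-error at most $\eps$. Obtain $L'$ from $L$ by replacing the lists on $W\triangleq U(\rho,\beta)\cap U(\rho',\beta)$ by $\{b\}$. Then the two anchors are joined by a sequence of $L'$-error at most $md\eps$.
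\end{claim}
\begin{proof}
Give each $g_i$ its own copy of $\rho$. For $i=1,\dots,p$ in turn, change the $i$th copy into $\rho'$ by moving its $d$ components, one after another, along the given sequence. The values of $t(g_1(\cdot),\dots,g_p(\cdot))$ form a reconfiguration sequence between the anchors.

Each term $\sigma$ of the new sequence is computed from $pd$ terms of the old one. Its cost is at most the sum of their costs. Suppose that all $pd$ terms have values in $L_v$ at a variable $v$. Then $\sigma(v)\in L_v$. If $v\in W$, then in addition every copy other than the moving one equals $\beta$ at $v$. The arguments of $t$ at $v$ therefore lie in $\langle\beta\rangle$ and differ from $(a_1,\dots,a_p)$ in at most one position, so $\sigma(v)=b$. In either case $\sigma(v)\in L'_v$. A union bound gives $\err_{L'}(\sigma)\le pd\eps$.
\end{proof}

The detour may be longer than the original sequence. Its advantage is that it uses smaller lists. The following standard estimate shows that such detours are plentiful.

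\begin{claim}\label{clm:overlap}
If $U_1,\dots,U_p$ have measure at least $\kappa$ and their pairwise intersections have measure less than $\kappa^2/2$, then $p\le2/\kappa$.
\end{claim}
\begin{proof}
Let $S\triangleq\sum_i\mu(U_i)\ge p\kappa$. Then
$S^2\le\E_\mu[(\sum_i\mathbf 1_{U_i})^2]\le S+p^2\kappa^2/2\le S+S^2/2$.
Thus $S\le2$.
\end{proof}

\subsection{Putting It Together}\label{subsec:together}

\begin{proof}[Proof of Lemma~\ref{lem:lists}]
Let $w(L)\triangleq\mu\{v\mid|L_v|=d\}$ and $\eps_j\triangleq(\eta/3)(md)^{-j}$. We prove the following by a second induction, on $j\ge0$:
\begin{quote}
There is a constant $N_j$ such that, whenever all lists have size at most $d$ and $w(L)<j\kappa^2/2$, the endpoints of any sequence of $L$-error at most $\eps_j$ are $(\delta,N_j)$-connected.
\end{quote}
The case $j=0$ is vacuous, and any $j>2/\kappa^2$ gives the lemma. Let $j\ge1$, and consider such a sequence of positive length.

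Cut it greedily into segments. Each segment begins at the last term of its predecessor and ends as soon as it contains a witness or reaches the end of the sequence. Choose a witness and its anchor in each segment. Only the final segment can lack a witness; in that case, use any of its terms as its anchor.

A segment with its last term removed contains no witness. (A single assignment contains none, because $d\ge2$.) By Claim~\ref{clm:nowitness}, any two terms of a segment are $(\delta/d,M+1)$-connected. By Observation~\ref{obs:poly}(b), the anchor is $(\delta,M')$-connected to every term of its segment, where $M'\triangleq d(M+1)$.

Define a graph on the segments with two kinds of edges.
\begin{itemize}
\item Join consecutive segments. They share a term, so their anchors are $(\delta,2M')$-connected.
\item Join two segments whose witnesses have the same pattern and whose sets $U$ intersect in measure at least $\kappa^2/2$. Claim~\ref{clm:detour} joins their anchors by a sequence of $L'$-error at most $\eps_{j-1}$, where $w(L')<(j-1)\kappa^2/2$. So their anchors are $(\delta,N_{j-1})$-connected.
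\end{itemize}
Take a shortest path from the first segment to the last. Its vertices in odd positions are pairwise nonadjacent. By Claim~\ref{clm:overlap}, at most $2/\kappa$ of them have any given pattern. The path therefore has at most $4|A|^d/\kappa+2$ vertices. Following its anchors proves the statement with
\[
N_j\triangleq 2M'+\bigl\lceil4|A|^d/\kappa+2\bigr\rceil\max\{2M',N_{j-1}\}.\qedhere
\]
\end{proof}

\section{Hardness of Approximation for All Other Languages}\label{sec:hard}

We reduce from \textsf{3-SAT Reconfiguration}. An instance $(\psi,x_\sss,x_\ttt)$ consists of a 3-CNF formula and two solutions. Let $\Delta_\psi$ be the least length of a sequence of solutions from $x_\sss$ to $x_\ttt$, or $\infty$ if there is none. Deciding whether $\Delta_\psi<\infty$ is \PSPACE-complete, and there is an infinite family of instances with $2^{|\psi|^{\Omega(1)}}\le\Delta_\psi<\infty$ \cite{GKMP09}. Hence the second part of Theorem~\ref{thm:main} follows from the next theorem.

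\begin{theorem}\label{thm:hard}
Suppose that $\Gamma^*$ does not have bounded width. There is $\delta>0$ such that, for every $\eps>0$, a polynomial-time algorithm maps $(\psi,x_\sss,x_\ttt)$ to an instance of $\mathsf{CSP}(\Gamma)$ and two satisfying assignments with the following properties.
\begin{description}
\item[(Completeness)] If $\Delta_\psi<\infty$, then they are joined by a sequence of cost at most $2\eps$.
\item[(Soundness)] If they are joined by a sequence of cost at most $\delta$ and length $\ell\ge1$, then $\Delta_\psi\le\ell\cdot\mathrm{poly}(|\psi|)$.
\end{description}
\end{theorem}

Section~\ref{subsec:formula} creates a gap, Section~\ref{subsec:linear} passes to linear equations, and Section~\ref{subsec:gadget} passes to $\Gamma$. The reductions maintain a stronger form of completeness. An \emph{$\eps$-chain} is a list of assignments of cost at most $\eps$ in which consecutive assignments are $\eps$-close. By Observation~\ref{obs:close}, it yields a reconfiguration sequence of cost at most $2\eps$.

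\subsection{A Formula with a Gap}\label{subsec:formula}

The first step is a variant of the proofs of RIH \cite{HO24,GKMRW}. We include it to keep track of lengths. It uses assignment testers in the following standard form.

\begin{theorem}[\cite{BGHSV06,DR06}]\label{thm:tester}
For every $\xi>0$, there are $\gamma_0>0$ and a polynomial-time algorithm that turns a circuit into a 3-CNF formula on its inputs and some auxiliary variables, with the following properties. Every accepted input extends, in polynomial time, to a satisfying assignment. If an input has relative Hamming distance more than $\xi$ from all accepted inputs, then each extension has cost more than $\gamma_0$.
\end{theorem}

By repeating clauses and adding tautologies, we may assume that every variable occurs in a clause.

\begin{lemma}\label{lem:formula}
There is $\gamma>0$ such that, for every fixed $N\ge3$, a polynomial-time algorithm maps $(\psi,x_\sss,x_\ttt)$ to a 3-CNF formula $\varphi$ and two solutions $\sigma_\sss,\sigma_\ttt$ with the following properties. The formula has at least $N$ clauses, and every variable occurs in it. If $\Delta_\psi<\infty$, then $\sigma_\sss$ and $\sigma_\ttt$ are joined by a $\frac1N$-chain of solutions. If they are joined by a sequence of cost at most $\gamma$ and length $\ell$, then $\Delta_\psi\le2\ell$.
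\end{lemma}
\begin{proof}
Fix an explicit binary linear code of constant relative distance $\xi_0$ \cite{Jus72}. Consider the circuit that accepts two strings if they encode solutions of $\psi$ differing in at most one variable. Apply Theorem~\ref{thm:tester} with $\xi=\xi_0/5$. Create $N$ left blocks and $N$ right blocks of variables. On each left--right pair, place a copy of the tester with its own auxiliary variables. This defines $\varphi$.

In $\sigma_\sss$ all blocks encode $x_\sss$, and in $\sigma_\ttt$ all blocks encode $x_\ttt$. The auxiliary variables take the values computed in Theorem~\ref{thm:tester}. To simulate a step of $\psi$, update the blocks one at a time, each together with the auxiliary variables of its testers. Each update preserves satisfaction and touches at most a $\frac1N$-fraction of the clauses.

For soundness, let $\gamma\triangleq\gamma_0/10$ and decode every block to a nearest codeword, breaking ties by a fixed rule. Call a left--right pair \emph{good} if it decodes to equal or adjacent solutions of $\psi$. In an assignment of cost at most $\gamma$, at least $90\%$ of the pairs are good. So some left block is good with at least $0.9N$ right blocks; call its decoding a \emph{centre}. For two consecutive assignments, at least $0.8N>1$ right blocks are good with both chosen left blocks, and one of them is not changed by the step. The two centres are therefore joined by at most two steps through solutions. The first centre is $x_\sss$ and the last is $x_\ttt$.
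\end{proof}

\subsection{Gap-preserving Reduction to Linear Equations}\label{subsec:linear}

This is the main step of the hardness proof.

\begin{lemma}\label{lem:linear}
Let $G$ be a nontrivial finite abelian group, and let $\delta_0\triangleq10^{-5}$. For every $\eps>0$, a polynomial-time algorithm maps $(\psi,x_\sss,x_\ttt)$ to a system of equations of the form $x+y=z$ over $G$ and two solutions $F_\sss,F_\ttt$ with the following properties. If $\Delta_\psi<\infty$, then they are joined by an $\eps$-chain. If they are joined by a sequence of cost at most $\delta_0$ and length $\ell\ge1$, then $\Delta_\psi\le\ell\cdot\mathrm{poly}(|\psi|)$.
\end{lemma}

\paragraph{Reduction.}
Assume that $1/\eps$ is an integer, and put $K\triangleq1/\eps+2$. Choose an integer $J$ so large that
\begin{equation}\label{eq:J}
\frac{24\eta}{\gamma}+\frac{16K^2}{J\gamma^2}\le0.07,
\qquad\text{where }\eta\triangleq\sqrt{2/J}+K/J.
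\end{equation}
Let $k\triangleq3J$, apply Lemma~\ref{lem:formula} with $N=100k/\eps$, and let $n$ be the number of variables of $\varphi$. Repeated clauses are regarded as distinct objects.

A \emph{sample} consists of independent uniform clauses $C_1,\dots,C_k$, a uniform variable $v_i$ of each $C_i$, and a uniform $j\in[J]$. Write
\[
T\triangleq\{C_1,\dots,C_k\},\qquad u\triangleq(v_1,\dots,v_j),\qquad U\triangleq\{v_1,\dots,v_j\}.
\]
Let $\Sat(T)$ be the set of assignments to the variables of $T$ that satisfy all its clauses.

The unknowns are arranged in tables. For each possible $T$, there is an unknown $F_T(f)$ for every $f\colon\Sat(T)\to G$. For each possible $U$, there is an unknown $F_U(h)$ for every $h\colon\{0,1\}^U\to G$.

To draw an equation, take a sample and uniform functions $f,g\colon\Sat(T)\to G$ and $h\colon\{0,1\}^U\to G$. Put $\hat h(s)\triangleq h(s|_U)$ for $s\in\Sat(T)$. Also draw a noise function $e\colon\Sat(T)\to G$. It is zero on the restrictions of $\sigma_\sss$ and $\sigma_\ttt$. At every other point, independently, it is uniform in $G$ with probability $\eps$ and zero otherwise. Output one of the following with probability $\frac13$ each:
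\begin{align}
F_T(f)+F_T(g)&=F_T(f+g),\label{eq:lin}\\
F_T(f)+F_T(g)&=F_T(f+g+e),\label{eq:noise}\\
F_T(g)+F_U(h)&=F_T(g+\hat h).\label{eq:cons}
\end{align}
Since $k$ is constant, a multiset of polynomially many equations realizes this distribution.

A solution $\sigma$ of $\varphi$ is \emph{encoded} by letting $F_T(f)$ and $F_U(h)$ be the values of $f$ and $h$ at the restrictions of $\sigma$. Let $F_\sss$ and $F_\ttt$ encode $\sigma_\sss$ and $\sigma_\ttt$. By the choice of the noise, both satisfy all equations.

\paragraph{Completeness.}
An encoded solution can violate only \eqref{eq:noise}, so its cost is at most $\eps$. Suppose that two solutions are $\frac1N$-close. An equation can involve an unknown on which their encodings differ only if some clause of $T$ contains a changed variable. This has probability at most $k/N\le\eps$. Encoding the chain of Lemma~\ref{lem:formula} thus gives an $\eps$-chain.

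\paragraph{Soundness.}
We decode tables into short formal sums, extend the terms of these sums to assignments for $\varphi$, and then exhibit a conserved quantity.

A \emph{formal sum} on a finite set $Y$ is a map $S\colon Y\to\End(G)$. Its support is $\supp S\triangleq\{s\mid S(s)\ne0\}$. Formal sums correspond bijectively to homomorphisms $G^Y\to G$, through $f\mapsto\sum_sS(s)(f(s))$. For a formal sum of partial assignments, define its restriction to a set $U$ of variables by
\[
S|_U(a)\triangleq\sum_{s\,:\,s|_U=a}S(s).
\]
Terms may cancel under restriction.

Fix an assignment $F$ to the unknowns. Let $\Lambda_U$ be a homomorphism nearest to the table $F_U$. Let $S_T$ be a homomorphism nearest to $F_T$ if its support has size at most $K$, and let $S_T\triangleq0$ otherwise. Ties are broken by a fixed rule.

\begin{claim}\label{clm:local}
If $\cost(F)\le\delta_0$, then $\Pr[S_T|_U=\Lambda_U]\ge0.99$.
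\end{claim}
\begin{proof}
By Markov's inequality, with probability at least $1-900\delta_0\ge0.99$ over the sample, each of \eqref{eq:lin}--\eqref{eq:cons} has conditional failure probability at most $0.01$. Fix such a sample.

The linearity theorem of Blum, Luby, and Rubinfeld \cite{BLR93} says that a map between finite groups that fails the test \eqref{eq:lin} with probability $\zeta<\frac16$ is within relative distance $2\zeta$ of a homomorphism. So $F_T$ is within $0.02$ of a homomorphism $S$. It is the unique nearest one, because distinct homomorphisms differ on at least half of their domain.

Each argument in \eqref{eq:noise} is uniform, so $S$ maps $e$ to a nonzero element with probability at most $0.07$. Suppose that $|\supp S|>K$. Then at least $1/\eps$ points of the support are subject to noise. With probability at least $\frac12$, one of them receives a uniform value, and then the image of $e$ is nonzero with probability at least $\frac12$. This is a contradiction, so $S_T=S$.

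Finally, \eqref{eq:cons} shows that $F_U$ is within $0.05$ of the homomorphism corresponding to $S|_U$. Hence $\Lambda_U=S|_U$.
\end{proof}

For a tuple $u=(v_1,\dots,v_j)$ and a variable $w$, consider the distribution of $S_T|_{U\cup\{w\}}$ conditioned on $u$ and on $v_{j+1}=w$. Let $\Lambda_{u,w}$ be a most likely outcome among the formal sums that restrict to $\Lambda_U$. For $a\in\supp\Lambda_U$, define the \emph{decoded assignment} $\sigma_{u,a}$ for $\varphi$ as follows. If exactly one element of $\supp\Lambda_{u,w}$ extends $a$, let $\sigma_{u,a}(w)$ be its value at $w$. Otherwise let $\sigma_{u,a}(w)\triangleq0$.

A variable $w$ of $T$ is \emph{faulty} for $(F,u)$ if $S_T|_U=\Lambda_U$ and at least one of the following holds:
\begin{enumerate}
\item[(i)] $S_T|_{U\cup\{w\}}\ne\Lambda_{u,w}$;
\item[(ii)] two elements of $\supp S_T$ agree on $U$ but differ at $w$.
\end{enumerate}
If $S_T|_U=\Lambda_U$ and $w$ is not faulty, then
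\begin{equation}\label{eq:extend}
\sigma_{u,a}(w)=s(w)\quad\text{whenever }s\in\supp S_T\text{ and }s|_U=a\in\supp\Lambda_U.
\end{equation}
Indeed, all elements of $\supp S_T$ extending $a$ agree at $w$. So $\Lambda_{u,w}$ has the coefficient $\Lambda_U(a)\ne0$ at $s|_{U\cup\{w\}}$ and vanishes at any other extension of $a$.

The next bound tends to zero as $J$ grows, although the error in Claim~\ref{clm:local} is a fixed constant.

\begin{claim}\label{clm:fault}
For each $i>J$, the clause $C_i$ contains a faulty variable with probability at most $3\eta$.
\end{claim}
\begin{proof}
By symmetry we may consider $C_{j+1}$ instead. Given the clauses and $u$, each variable of $C_{j+1}$ is chosen as $v_{j+1}$ with probability at least $\frac13$. So it suffices to show that $v_{j+1}$ is faulty with probability at most $\eta$.

The number of distinct restrictions of $\supp S_T$ to $\{v_1,\dots,v_j\}$ is nondecreasing in $j$ and at most $K$. It increases whenever (ii) holds for $v_{j+1}$. Thus (ii) has probability at most $K/J$.

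For (i), let $Z_j\triangleq S_T|_{\{v_1,\dots,v_j\}}$. For fixed $j$, define
\[
p_j\triangleq\E\sum_Z\Pr[Z_j=Z\mid v_1,\dots,v_j]^2,\qquad
q_j\triangleq\E\sum_Z\Pr[Z_j=Z\mid v_1,\dots,v_{j+1}]^2.
\]
Condition on $v_1,\dots,v_j$, and let $X$ be the indicator of $Z_j=Z$. The functions $\E[X\mid v_i]-\E X$ for $j<i\le k$ are projections of $X$ onto mutually orthogonal subspaces. They have equal norms, since $T$ does not depend on the order of its clauses. By Bessel's inequality, each has squared norm at most $\E X/(k-j)$. Summing over $Z$ gives $q_j-p_j\le1/(k-j)\le1/(2J)$. Therefore
\begin{equation}\label{eq:telescope}
\frac1J\sum_{j=1}^J(q_j-p_{j+1})\le\frac{1/2+p_1-p_{J+1}}{J}\le\frac2J.
\end{equation}

Now condition on $v_1,\dots,v_{j+1}$. Let $x\triangleq\Pr[Z_j=\Lambda_U]$ and $y\triangleq\Pr[Z_{j+1}=\Lambda_{u,v_{j+1}}]$. Since $Z_{j+1}$ determines $Z_j$, each $Z$ contributes the nonnegative amount
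\[
\Pr[Z_j=Z]^2-\sum_{Z'\,:\,Z'|_U=Z}\Pr[Z_{j+1}=Z']^2
\]
to the quantity whose expectation is $q_j-p_{j+1}$. For $Z=\Lambda_U$, this amount is at least $x^2-xy\ge(x-y)^2$. By \eqref{eq:telescope} and the Cauchy--Schwarz inequality, a fault of type (i) has probability $\E[x-y]\le\sqrt{2/J}$.
\end{proof}

For an assignment $\sigma$ for $\varphi$, let $\dist(\sigma)$ be the least length of a sequence of cost at most $\gamma$ from $\sigma_\sss$ to $\sigma$, or $\infty$ if there is none. For an integer $D\ge0$, define
\[
\Inv_D(F,u)\triangleq\sum_{a\in\supp\Lambda_U\,:\,\dist(\sigma_{u,a})\le D}\Lambda_U(a)\ \in\End(G).
\]
To compare two such sums, extend the sample by an independent uniform $j'\in[J]$. Put $u'\triangleq(v_{J+1},\dots,v_{J+j'})$, and let $U'$ be its underlying set. Then $u$ and $u'$ are independent, and $(T,u')$ has the same distribution as $(T,u)$.

\begin{claim}\label{clm:conserve}
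Let $F$ and $F'$ have cost at most $\delta_0$ and differ in at most one unknown. With probability at least $0.9$, we have $\Inv_D(F,u)=\Inv_D(F',u')$ for all but at most $Kn$ values of $D$.
\end{claim}
\begin{proof}
Primes mark the objects decoded from $F'$. Call $C_{2J+1},\dots,C_{3J}$ the \emph{fresh} clauses. Let $\mathcal D$ consist of all the assignments $\sigma_{u,a}$ and $\sigma'_{u',a'}$. Consider three events.
\begin{enumerate}
\item $S_T=S'_T$, $S_T|_U=\Lambda_U$, and $S'_T|_{U'}=\Lambda'_{U'}$.
\item At most $\gamma J/4$ fresh clauses contain a variable that is faulty for $(F,u)$ or $(F',u')$.
\item For each of the following sets of clauses, its density in $\varphi$ exceeds its frequency among the fresh clauses by at most $\gamma/4$: the clauses violated by a member of $\mathcal D$, and the clauses containing a variable on which two given members of $\mathcal D$ differ.
\end{enumerate}
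Only one table can change, and $T$ equals any fixed set with probability at most $k/N\le0.01$. With Claim~\ref{clm:local}, this shows that the first event fails with probability at most $0.03$. By Claim~\ref{clm:fault}, symmetry, and Markov's inequality, the second fails with probability at most $24\eta/\gamma$.

The first event implies $|\mathcal D|\le2K$. The set $\mathcal D$ is determined by $u$ and $u'$, and the fresh clauses are independent of these. When $|\mathcal D|\le2K$, the third event concerns at most $4K^2$ sets. By Chebyshev's inequality, each fails with probability at most $4/(J\gamma^2)$. By \eqref{eq:J}, all three events hold with probability at least $0.9$. Assume that they do.

Join two elements of $\supp S_T$ if they agree on $U$ or on $U'$, and let $Q$ be a connected component of this graph. Say that $\sigma_{u,a}$ is \emph{attached} to $Q$ if $a$ is the restriction of an element of $Q$, and likewise for $\sigma'_{u',a'}$.

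On a fresh clause without faulty variables, all elements of $Q$ coincide, because (ii) fails. By \eqref{eq:extend}, all attached assignments agree with them on this clause, and hence satisfy it. By the second and third events, the attached assignments have cost at most $\gamma/2$ and are pairwise $\gamma/2$-close. By Observation~\ref{obs:close}, their values of $\dist$ are all infinite or differ by at most $n$.

There are at most $K$ components. So for all but $Kn$ values of $D$, each component $Q$ has a number $\chi_Q\in\{0,1\}$ that equals the indicator of $\dist(\sigma)\le D$ for every $\sigma$ attached to $Q$. (Take $\chi_Q=0$ if nothing is attached.) For such $D$,
\[
\Inv_D(F,u)=\sum_Q\chi_Q\sum_{s\in Q}S_T(s)=\Inv_D(F',u').
\]
For the first equality, group $\supp S_T$ by restriction to $U$. Each group lies in one component, and the coefficients in the group of $a$ add up to $\Lambda_U(a)$. Groups with $a\notin\supp\Lambda_U$ contribute zero. The second equality follows in the same way from $U'$.
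\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:linear}]
It remains to prove soundness. Let $F^{(0)}=F_\sss,\dots,F^{(\ell)}=F_\ttt$ be a sequence of cost at most $\delta_0$, and put $D^*\triangleq20Kn\ell$. We show that $\dist(\sigma_\ttt)\le D^*$. Lemma~\ref{lem:formula} then gives $\Delta_\psi\le40Kn\ell$.

Suppose that $\dist(\sigma_\ttt)>D^*$, and choose $D$ uniformly from $\{0,\dots,D^*-1\}$. For each step, the probability that the event of Claim~\ref{clm:conserve} holds and $D$ is exceptional is at most $1/(20\ell)$. Summing over the steps and averaging, we can fix one $D$ such that
\[
\Pr\bigl[\Inv_D(F^{(i-1)},u)=\Inv_D(F^{(i)},u')\bigr]\ge0.85\qquad\text{for all }i\in[\ell].
\]
If two independent random variables agree with probability at least $0.85$, then the first takes some value with probability at least $0.85$, and the second takes that value with probability at least $0.7$. Hence each $\Inv_D(F^{(i)},u)$ has a majority value, and this value does not depend on $i$.

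When $F$ encodes a solution $\sigma$, each of $S_T$, $\Lambda_U$, and $\Lambda_{u,w}$ has a single term, namely the restriction of $\sigma$ with coefficient $\mathrm{id}_G$. The only decoded assignment is $\sigma$. Thus $\Inv_D(F_\sss,u)=\mathrm{id}_G$ and $\Inv_D(F_\ttt,u)=0$ for every $u$. As $G$ is nontrivial, this is a contradiction.
\end{proof}

\subsection{Gap-preserving Reduction from Linear Equations to $\mathsf{CSP}(\Gamma)$}\label{subsec:gadget}

\begin{proof}[Proof of Theorem~\ref{thm:hard}]
By Lemma~\ref{lem:fold}, we may assume that $\Gamma=\Gamma^\circ$. Take $B$, $G$, and $\pi$ from Theorem~\ref{thm:algebra}(b), and let $E$ be the multiset of equations from Lemma~\ref{lem:linear}.

We use the standard gadget whose solutions are polymorphisms. Let $m\triangleq|R_\pi|$. The variables of the gadget are the elements of $A^m$. For every $R\in\Gamma$ and every matrix whose $m$ columns belong to $R$, impose $R$ on the rows of the matrix. Let $c$ be the number of these constraints. Call the constant tuple $(a,\dots,a)$ the \emph{parameter} $p_a$. The solutions with $p_a=a$ for all $a$ are exactly the $m$-ary polymorphisms of $\Gamma^*$.

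The three \emph{terminals} are the rows of a matrix whose columns list $R_\pi$. They are distinct and nonconstant, since $R_\pi$ contains preimages of $(g,0,g)$, $(0,g,g)$, and $(0,0,0)$ for any $g\ne0$. When the parameters are correct, the triples of values that solutions give to the terminals are exactly those in $R_\pi$. Indeed, polymorphisms preserve $R_\pi$, and the projections attain all its triples.

\paragraph{Reduction.}
Let $\theta_0\triangleq\min\{\delta_0/2,1/(4r)\}$. By repeating equations, assume that $|E|\ge1/\theta_0$. For each $e\in E$, create a copy of the gadget whose terminals are the three unknowns of $e$. All its other variables are new, including its parameters $p_{e,a}$.

Since $\Gamma$ need not contain constants, we hold the parameters in place by \emph{freezing constraints}. Let $q$ be the number of pairs $(R,\mathbf a)$ with $R\in\Gamma$ and $\mathbf a\in R$. To draw a freezing constraint, choose such a pair uniformly, say with $\mathbf a=(a_1,\dots,a_s)$. Then choose independent uniform $e_1,\dots,e_s\in E$, and impose
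\[
R(p_{e_1,a_1},\dots,p_{e_s,a_s}).
\]
Repeat constraints so that the gadgets and the freezing constraints each make up half of the instance. The size remains polynomial.

We \emph{lift} an assignment to the unknowns as follows. Apply a fixed right inverse of $\pi$ to its values, and set $p_{e,a}=a$. Complete each gadget by a fixed rule that depends only on its terminals and satisfies the gadget whenever its equation holds. The two given assignments are the lifts of $F_\sss$ and $F_\ttt$. They satisfy all constraints.

\paragraph{Completeness.}
A lift violates constraints only in the gadgets of violated equations. Changing some unknowns affects only the gadgets of the equations containing them, and it never affects a parameter. So an $\eps$-chain lifts to an $\eps$-chain, which yields a sequence of cost at most $2\eps$.

\paragraph{Soundness.}
Consider a sequence between the two lifts whose cost is at most
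\[
\delta\triangleq\min\Bigl\{\frac{\theta_0}{4q|A|^2},\ \frac{\delta_0}{4c}\Bigr\}.
\]
This constant depends only on $\Gamma$. For a term of the sequence, let $\theta$ be the fraction of gadgets that have an incorrect parameter. We claim that $\theta\le\theta_0$ throughout.

Initially $\theta=0$, and a step changes it by at most $1/|E|\le\theta_0$. If the claim fails, then some term has $\theta_0<\theta\le2\theta_0\le1/(2r)$. For some $a\ne b$, at least a $\theta/|A|^2$-fraction of the equations $e$ have $p_{e,a}=b$. Since $b$ does not dominate $a$, there are a pair $(R,\mathbf a)$ and a position $i$ with $a_i=a$ such that replacing this entry by $b$ leaves $R$. A freezing constraint for this pair is violated if $p_{e_i,a}=b$ and its other entries are correct. So the cost of the term is at least
\[
\frac1{2q}\cdot\frac{\theta}{|A|^2}\cdot(1-\theta)^{r-1}\ge\frac{\theta}{4q|A|^2}>\delta,
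\]
a contradiction.

Extend $\pi$ arbitrarily to $A$ and apply it to the values of the unknowns. This gives a sequence of the same length from $F_\sss$ to $F_\ttt$. If an equation is violated, then its gadget has an incorrect parameter or a violated constraint. The new sequence therefore has cost at most $\theta_0+2c\delta\le\delta_0$, and Lemma~\ref{lem:linear} completes the proof.
\end{proof}

\section{Applications}

\subsection{Boolean Satisfiability}

\begin{corollary}
A Boolean constraint language falls under the first case of Theorem~\ref{thm:main} if all its relations are Horn, all are dual Horn, or all are definable by 2-CNF formulas. Every other Boolean language falls under the second case.
\end{corollary}
\begin{proof}
If some value is dominated, then all relations are closed downwards or all are closed upwards. They are then Horn or dual Horn, respectively, and $\Gamma^*$ has a one-element domain. Otherwise $\Gamma^*$ is $\Gamma$ with both constants. Such a language has bounded width exactly in the three listed cases \cite{Sch78,FV98}.
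\end{proof}

\subsection{Graph Colourings}

An undirected graph $H$ is a language with one binary relation, and its solutions are the $H$-colourings of the input graph.

\begin{corollary}
Every loopless nonbipartite graph $H$ falls under the second case of Theorem~\ref{thm:main}.
\end{corollary}
\begin{proof}
Folding maps $H$ homomorphically to its induced subgraph $H^\circ$, which is therefore loopless and nonbipartite. Such a graph does not have bounded width, with or without constants \cite{Bul05,LZ07}.
\end{proof}

This includes 3-colouring, whose exact reconfiguration problem is in \cP{} \cite{CHJ11}.

\subsection{Energy Barriers of Linear Codes}

Given a multiset of binary parity checks and a codeword $z$, consider the ways of changing $0$ into $z$ one bit at a time. The \emph{energy barrier} of $z$ is the least possible maximum number of violated checks.

\begin{corollary}
Approximating the energy barrier of a given codeword within any constant factor is \PSPACE-hard, even if every check involves at most three bits.
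\end{corollary}
\begin{proof}
Apply Lemma~\ref{lem:linear} with $G=\mathbb Z_2$, and let $z\triangleq F_\sss+F_\ttt$. Translation by $F_\sss$ preserves costs. So the barrier is at most a $2\eps$-fraction of the checks if $\Delta_\psi<\infty$, and more than a $\delta_0$-fraction otherwise.
\end{proof}

\section{Conclusions}

Under almost perfect completeness, every finite constraint language either admits approximate reconfiguration sequences of linear length or has a \PSPACE-complete gap problem. The theorem leaves three questions open. First, it does not classify gap problems with perfect completeness, or with completeness bounded away from $1$. Second, in the bounded-width case it shows that short sequences exist, but does not find them in polynomial time. Third, our bound on $1/\eps$ in that case is a tower of exponentials whose height grows with the domain, and we do not know the true dependence on $\delta$.

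\end{document}
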